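\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Negative second intermediate Ricci curvature]{Negative second intermediate Ricci curvature in every homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete metrics with $\Ric_2<0$, that is, with $\sec(u,v)+\sec(u,w)<0$ for all orthonormal $u,v,w$. For every $d$-dimensional manifold $M$, every $m\geq d+3$ and every $\eps>0$, the product $M\times\bbR^m$ has a complete metric with $\sec\geq-1$ and $\Ric_2\leq-1+\eps$. This is sharp, since for $\eps=0$ these inequalities force $M$ to be aspherical. Every open manifold of dimension $3\leq n\leq6$ has a complete metric with $\Ric_2<0$. Every closed manifold of dimension $3\leq n\leq 8$ has one after a connected sum with a simply connected manifold. In particular, all finitely presented groups are fundamental groups of closed $n$-manifolds with $\Ric_2<0$ for $4\leq n\leq8$.
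\end{abstract}
\maketitle

\section{Introduction}

By the Cartan--Hadamard theorem, a complete manifold of negative sectional curvature is aspherical. Negative Ricci curvature has no topological consequences at all in dimensions $n\geq3$. The intermediate Ricci curvatures lie between these two conditions: one writes $\Ric_k<c$ if
\[
\sec(u,v_1)+\dots+\sec(u,v_k)<c
\]
for all orthonormal $u,v_1,\dots,v_k$. This leads to the question at which $k$ the topological restrictions disappear, and in particular whether any of them survive for $k=2$.

For $k=n-1$, Gao and Yau constructed metrics of negative Ricci curvature on closed $3$-manifolds \cite{GY}, and Brooks gave a construction starting from hyperbolic orbifolds \cite{Br}. Lohkamp then proved that every manifold of dimension at least three has a complete metric of this kind \cite{Lo}. For $k=1$, Anderson found complete negatively curved metrics on vector bundles over closed negatively curved manifolds \cite{An1}. Recently, Wang and Zhu showed that a negatively curved manifold with convex boundary can be extended to an asymptotically hyperbolic manifold with any conformal infinity, and that $1$-handles can be attached to it \cite{WZ}.

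In this paper, we treat $k=2$. We show that $\Ric_2<0$ puts no restriction on the homotopy type of a complete manifold. In fact, every manifold, multiplied with a Euclidean space of sufficiently large dimension, has a complete metric with $\sec\geq-1$ and $\Ric_2\leq-1+\eps$, see Theorem \ref{stable}. The case $\eps=0$ is covered by the Cartan--Hadamard theorem, so neither $k$ nor the constant can be improved. In small dimensions we obtain more. All open manifolds of dimension $3\leq n\leq6$ have complete metrics with $\Ric_2<0$, see Theorem \ref{open}. So do all closed manifolds of dimension $3\leq n\leq8$ after adding a simply connected summand, see Theorem \ref{closed}. We do not obtain the full analogue of Lohkamp's theorem. For instance, the case of $S^5$ remains undecided.

Our metrics are built handle by handle at conformal infinity, which is also how $1$-handles are attached in \cite{WZ}. For handles of higher index the core has to satisfy the curvature condition itself. In large codimension we replace the core by a punctured hyperbolic manifold and cancel the unwanted topology by further handles, in the spirit of Kan and Thurston \cite{KT}. In small dimensions we use a deformation of hyperbolic cusps that changes one direction of the cross section at a time.

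Section 2 fixes the curvature conditions and explains how to change a metric near infinity. Section 3 contains the deformation of cusps, and Section 4 the attachment of handles. In Section 5 we find cusped hyperbolic manifolds inside simply connected closed manifolds. The existence theorems are proved in Section 6, where large codimension and small dimension are handled separately. The last section discusses consequences and the cases left open.

\section{Asymptotically hyperbolic metrics}

Throughout, $n\geq3$. We denote by $I$ the curvature tensor of constant curvature $1$. We consider the following conditions on algebraic curvature tensors, where $0<\eps<1$:
\begin{align*}
\cN&:\quad \Ric_2<0,\\
\cP_\eps&:\quad \sec>-1-\eps\quad\text{and}\quad\Ric_2<-1+\eps.
\end{align*}
Each of them defines an open convex set containing $-I$. The letter $\cC$ stands for either condition.

\begin{lem}\label{diagonal}
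Let $e_0,\dots,e_{n-1}$ be an orthonormal basis such that the $e_i\wedge e_j$ are eigenvectors of the curvature operator, with sectional curvatures $K_{ij}$. Suppose there is a $c>0$ with $K_{01}<c$ and $K_{ij}\leq-c$ for all $\{i,j\}\neq\{0,1\}$. Then $\Ric_2<0$.
\end{lem}

\begin{proof}
Put $\sigma\coloneqq\max\{K_{01}+c,0\}<2c$. For orthonormal $u,v$ we have
\[
\sec(u,v)\leq-c+\sigma\langle u\wedge v,e_0\wedge e_1\rangle^2.
\]
The contraction of $e_0\wedge e_1$ with $u$ has norm at most $1$. By Bessel's inequality, $\sec(u,v)+\sec(u,w)\leq-2c+\sigma<0$.
\end{proof}

Let $E\subset\bbR^n$ be a subspace with orthogonal projection $u\mapsto\bar u$. For a curvature tensor $R$ on $E$, let $\widehat R$ be the sum of $-I$ and the pullback of $R+I_E$. Writing $R(a,b)$ for the unnormalized sectional curvature, we have
\begin{equation}\label{hat}
\widehat R(u,v)=R(\bar u,\bar v)-\big(1-|\bar u\wedge\bar v|^2\big)
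\end{equation}
for orthonormal $u,v$. In particular, if $R$ has negative sectional curvature then so does $\widehat R$.

\begin{lem}\label{scaling}
Let $\mathcal K$ be a compact set of curvature tensors on $E$ with $\Ric_2<0$. For all sufficiently small $\delta>0$ and all $R\in\mathcal K$, the tensor $\widehat{\delta R}$ has $\Ric_2<0$.
\end{lem}

\begin{proof}
By \eqref{hat}, the quantity to be estimated is
\[
\delta\big[R(\bar u,\bar v)+R(\bar u,\bar w)\big]-\big[2-|\bar u\wedge\bar v|^2-|\bar u\wedge\bar w|^2\big].
\]
Regard both brackets as functions on the compact space of all $(R,u,v,w)$. The second is nonnegative and vanishes only if $u,v,w\in E$. The first is negative on a neighborhood of this set. Outside that neighborhood the second bracket has a positive lower bound, and the first is bounded.
\end{proof}

Let $V$ be a compact manifold with boundary. A metric $g$ on $\Int V$ is \textit{asymptotically hyperbolic} if $g=x^{-2}\bar g$, where $\bar g$ is a smooth metric on $V$ and $x$ is a boundary defining function with $|dx|_{\bar g}=1$ on $\partial V$. Such a metric can be changed freely near $\partial V$. For negative sectional curvature, compare \cite{WZ}.

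\begin{lem}\label{infinity}
Let $g$ be an asymptotically hyperbolic metric satisfying $\cC$, let $K\subset\Int V$ be compact, and let $g'$ be any asymptotically hyperbolic metric defined near $\partial V$. Then there is a metric satisfying $\cC$ which equals $g$ on $K$ and $g'$ near $\partial V$.
\end{lem}

\begin{proof}
By \cite[Lemma 5.2]{GL} there are collars in which $g$ and $g'$ take the form $x^{-2}(dx^2+k_x)$ and $x^{-2}(dx^2+k'_x)$, with $k_x$ and $k'_x$ smooth up to $x=0$. After pulling $g$ back by a diffeomorphism supported outside $K$, the two collars agree near $\partial V$. Let $x=e^{-t}$. Choose a smooth $\chi:\bbR\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and consider
\[
dt^2+e^{2t}h_t,\qquad h_t\coloneqq\big(1-\chi(t/T)\big)k_x+\chi(t/T)k'_x.
\]
For $t\geq T$ the metrics $h_t$ stay in a compact family, and their first two $t$-derivatives are $O(1/T)$ in $C^1$. So the shape operator of the slices is $\mathrm{Id}+O(1/T)$, its first derivatives are $O(1/T)$, and the intrinsic curvature of the slices is $O(e^{-2T})$. By the Riccati, Gauss and Codazzi equations the curvature tensor is $-I+O(1/T)$ for $t\geq T$. It satisfies $\cC$ if $T$ is large.
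\end{proof}

\begin{defi}
A compact Riemannian $n$-manifold $V$, possibly empty and without closed components, is a \textit{$\cC$-stage} if its metric extends to an asymptotically hyperbolic metric satisfying $\cC$ on the interior of
\[
V^+\coloneqq V\cup(\partial V\times[0,1]).
\]
A stage $V'$ \textit{extends} $V$ if $V\subset\Int V'$, the metrics agree on $V$, and $\dist(V,\partial V')\geq1$.
\end{defi}

The last condition can always be arranged by adding a part of the collar to $V'$. If $V_1,V_2,\dots$ are stages and each extends the previous one, then their union is a complete manifold satisfying $\cC$.

\section{Deformations of cusps}

Consider a hyperbolic cusp $dt^2+e^{2t}g_T$ over a flat torus $(T^{n-1},g_T)$. The cross sections shrink as $t$ decreases. Under the condition $\Ric_2<0$ we can make the curvature radius shrink even faster.

\begin{prop}\label{cusp}
There are arbitrarily large numbers $\lambda$, and for each of them a number $\mu>0$, with the following property. For every flat torus $(T^{n-1},g_T)$ there is a metric $g$ with $\Ric_2<0$ on a cylinder $T^{n-1}\times[-\ell,0]$ such that
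\begin{align*}
g&=dt^2+e^{2t}g_T&&\text{near }t=0,\\
\mu^2g&=dt^2+e^{2(t+\ell)}\lambda^2g_T&&\text{near }t=-\ell.
\end{align*}
\end{prop}

\begin{proof}
Write $g_T=\sum_jdx_j^2$ with parallel one-forms $dx_j$. For large $L$ choose a smooth function $\alpha:[-L,0]\to(0,1]$ such that
\begin{enumerate}
\item $\alpha=1$ near both endpoints,
\item $\alpha=\frac1{2n}$ on $[-L+2n,-1]$,
\item $(1/\alpha)'<2$, that is, $\alpha'>-2\alpha^2$.
\end{enumerate}
Let $A(t)\coloneqq\int_0^t\alpha$ and $\kappa\coloneqq e^{A-t}$, and set
\[
g\coloneqq\kappa^{-2}dt^2+e^{2A}dx_1^2+e^{2t}\sum_{j\geq2}dx_j^2.
\]
This is a multiply warped product over an interval, so its curvature operator is diagonal in the coordinate directions. The unit normal of the slices is $e_0=\kappa\partial_t$, and $\kappa'=(\alpha-1)\kappa$. For distinct $i,j\geq2$ we obtain
\[
K_{01}=\kappa^2(\alpha-2\alpha^2-\alpha'),\qquad K_{0j}=K_{1j}=-\alpha\kappa^2,\qquad K_{ij}=-\kappa^2.
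\]
By (3), Lemma \ref{diagonal} applies with $c=\alpha\kappa^2$.

Near $t=0$ the metric is the given cusp. Put $a\coloneqq\int_{-L}^0\alpha$. Near $t=-L$ the function $\kappa$ is the constant $e^{L-a}$, and
\[
\kappa^2g=dt^2+e^{2(t+L)}\Big(e^{2(L-2a)}dx_1^2+e^{-2a}\sum_{j\geq2}dx_j^2\Big).
\]
Up to scale this is again a hyperbolic cusp. Lengths in its cross section have been multiplied by $e^{L-2a}$ in the first direction and by $e^{-a}$ in the others.

We repeat the construction for $x_2,\dots,x_{n-1}$ with the same $\alpha$, and concatenate the suitably scaled cylinders. In total, every direction is multiplied by
\[
\lambda=e^{L-2a}e^{-(n-2)a}=e^{L-na},
\]
and $\mu=e^{(n-1)(L-a)}$. Since $a\leq\frac L{2n}+2n+1$, we have $\lambda\to\infty$ as $L\to\infty$.
\end{proof}

\begin{defi}
A \textit{hyperbolic core} is a compact manifold obtained by cutting off the cusps of a complete noncompact hyperbolic manifold of finite volume whose cusp cross sections are tori. A closed manifold $X^k$ is \textit{roomy} if for every $R>0$ it has a metric with $\Ric_2<0$ containing a copy of the ball of radius $R$ in $\bbH^k$.
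\end{defi}

\begin{cor}\label{closing}
Let $Y^n$ be a closed manifold containing an $n$-dimensional hyperbolic core $W$. If $V\coloneqq Y\setminus\Int W$ is diffeomorphic to an $\cN$-stage, then $Y$ is roomy.
\end{cor}

\begin{proof}
Let $g_T$ be the flat metric on $\partial W=\partial V$. By Lemma \ref{infinity}, $\Int V$ has a metric with $\Ric_2<0$ which equals $d\tau^2+e^{2\tau}g_T$ for $\tau\geq\tau_0$. Attach the cylinders of Proposition \ref{cusp} to all components of $\partial W$, using the same $\lambda>e^{\tau_0}$ and $\mu$. Cut $\Int V$ at $\tau=\log\lambda$ and multiply the metric of $W$ and of the cylinders by $\mu^2$. The pieces then fit together smoothly. The hyperbolic region $\tau_0\leq\tau\leq\log\lambda$ contains embedded balls whose radii tend to infinity with $\lambda$.
\end{proof}

\section{Attaching handles}

We always add a collar before attaching a handle, so that the old manifold lies in the interior of the new one. Corners are smoothed without mention.

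Let $X^k$ be a closed connected manifold and $C\coloneqq X\setminus\Int D^k$. Given an embedding $\iota:S^{k-1}\times D^{n-k}\to\partial V$, we can glue $C\times D^{n-k}$ to $V$ along $\iota$. We call this \textit{attaching an $X$-handle}. An $S^k$-handle is an ordinary handle of index $k$.

\begin{prop}\label{handle}
Let $V$ be a $\cC$-stage, let $1\leq k\leq n-1$, and let $\iota$ be as above. There is an $R>0$ such that attaching an $X$-handle along $\iota$ yields a $\cC$-stage extending $V$ in each of the following cases:
\begin{enumerate}
\item $X=S^k$ and $k\leq2$.
\item $X$ is hyperbolic and contains an embedded ball of radius $R+3$.
\item $\cC=\cN$, $k\geq3$, and $X$ is roomy.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\bbH^n=\bbH^k\times\bbH^{n-k}$ with the metric
\[
\cosh^2\!\rho\;g_{\bbH^k}+g_{\bbH^{n-k}},
\]
where $\rho$ is the distance from the origin of $\bbH^{n-k}$. Let $r$ be the distance from the origin of $\bbH^k$, and put $U_R\coloneqq\{r>R\}\times\bbH^{n-k}$. In the closed ball $\overline{\bbH}{}^n$, the closures of the $U_R$ are half-tubular neighborhoods of the ideal sphere $\partial\bbH^k=S^{k-1}$, and they shrink to this sphere as $R\to\infty$.

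Use $\iota$ to identify one of these neighborhoods with a neighborhood of the attaching sphere, placed in $\partial V^+$. The hyperbolic metric near the sphere extends to an asymptotically hyperbolic metric $g'$ near $\partial V^+$: patch the compactified dual metrics with a partition of unity. By Lemma \ref{infinity} we may therefore assume that $V^+\setminus V$ contains $U_R$ isometrically for some $R$.

Suppose that $C$ has a metric $g_C$ in which a collar of $\partial C$ is isometric to $\{R\leq r\leq R+1\}\subset\bbH^k$, with $\partial C=\{r=R\}$. Replace $U_R$ by $C\times\bbH^{n-k}$ with the metric
\begin{equation}\label{warp}
\cosh^2\!\rho\;g_C+g_{\bbH^{n-k}}.
\end{equation}
Topologically, this attaches the $X$-handle. For $x=1/\cosh\rho$, multiplying \eqref{warp} by $x^2$ gives the product of $C$ with a round hemisphere. So the new metric is asymptotically hyperbolic. By the warped product formulas, the curvature tensor of \eqref{warp} is
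\[
(1-x^2)(-I)+x^2\widehat{R_C}.
\]
As $\cC$ is convex, it remains to choose $g_C$ such that $\widehat{R_C}$ satisfies $\cC$.

For $k=1$ take a long interval, and in case (2) take the complement of the ball of radius $R$. In both cases $\widehat{R_C}=-I$.

For $X=S^2$, continue the collar by a metric $dr^2+\varphi(r)^2d\theta^2$ with $0\leq\varphi''\leq\varphi$ and with $\varphi$ affine for $r\geq R+2$. The end is a flat cone. Close it off with a sufficiently magnified copy of some fixed cap for this cone. We obtain a disk whose Gauss curvature $K$ satisfies $-1\leq K<\eps$; for $\cC=\cN$ take $\eps=\frac12$. Then $\widehat{R_C}$ has $\sec\geq-1$. The estimate in the proof of Lemma \ref{diagonal} gives $\Ric_2\leq-2+(K+1)<-1+\eps$.

In case (3), choose a metric on $X$ with $\Ric_2<0$ that contains a hyperbolic ball of radius $R+3$, and multiply it by $\nu^2$ with $\nu\geq1$. By Lemma \ref{scaling}, $\widehat{R_X}$ satisfies $\cN$ if $\nu$ is large. On the ball, the metric is $dr^2+\nu^2\sinh^2(r/\nu)g_{S^{k-1}}$. At $r=\nu(R+2)$, both the value and the slope of this warping function are larger than those of $\sinh$ at $R+1$. Translate it so that the slope of the chord between these two points lies strictly between the two slopes. Then the two functions can be joined by a smooth $\varphi$ with $\varphi''>0$ and $\varphi'>1$. On the connecting annulus the curvatures $-\varphi''/\varphi$ and $(1-\varphi'^2)/\varphi^2$ are negative, so $\widehat{R_C}$ satisfies $\cN$ there by \eqref{hat}.
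\end{proof}

We call an index $k$ \textit{available} for $\cC$ if, in every dimension $n>k$, attaching a $k$-handle to a $\cC$-stage yields a $\cC$-stage extending it. A $0$-handle is a hyperbolic ball. So the indices $0,1,2$ are available for both conditions.

For case (2) we use Sullivan's theorem that every closed hyperbolic manifold has a stably parallelizable finite cover \cite{Su}. Together with residual finiteness, it provides closed stably parallelizable hyperbolic manifolds with arbitrarily large embedded balls in every dimension $k\geq3$.

To compare an $X$-handle with an ordinary one we use Wall's theorem \cite{Wa}: if $B^n$ is a compact cobordism, trivial along its sides, and $(B,\partial_+B)$ is $q$-connected with $q\leq n-4$, then $B$ is obtained from $\partial_-B$ by attaching handles of index at most $n-q-1$.

\begin{lem}\label{compare}
Let $X\times D^{n-k}$ be embedded in a closed connected manifold $Y^n$, and let $B$ be the closure of its complement. Suppose that $(B,D^k\times S^{n-k-1})$ is $q$-connected, where $q\leq n-4$. Then a connected sum of $V\cup_\iota(D^k\times D^{n-k})$ with $Y$ is obtained from $V$ by attaching an $X$-handle along $\iota$ and then handles of index at most $n-q-1$.

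If $Y=S^n$, the union of the $X$-handle and these further handles is the ordinary handle $D^k\times D^{n-k}$.
\end{lem}

\begin{proof}
The connected sum arises from $V$ by gluing in
\[
Y\setminus\Int(D^k\times D^{n-k})=(C\times D^{n-k})\cup B
\]
along $S^{k-1}\times D^{n-k}$. Here $B$ is a cobordism from $C\times S^{n-k-1}$ to $D^k\times S^{n-k-1}$, and Wall's theorem applies to it. The last statement follows from the disk theorem.
\end{proof}

\section{Hyperbolic cores in simply connected manifolds}

The sphere $S^3$ contains a hyperbolic core, for example the exterior of the figure-eight knot. Ivan\v si\'c found a link of five tori with hyperbolic complement in a $4$-sphere \cite{Iv1}, and this sphere is diffeomorphic to the standard one, see \cite{Iv2,Sa}. We put $X_3\coloneqq S^3$ and $X_4\coloneqq S^4$.

For $5\leq n\leq8$ we use the right-angled polytopes $P^n\subset\bbH^n$ of finite volume of Potyagailo and Vinberg \cite{PV}, and the construction of manifolds from colorings of their facets as in \cite{IMM}. We recall their combinatorics. Let $\Delta_8$ be the set of roots of $E_8$, of squared length $2$. Let $\Delta_{n-1}$ be the set of elements of $\Delta_n$ having scalar product $1$ with one fixed element of $\Delta_n$. The convex hull of $\Delta_n$ is the Gosset polytope dual to $P^n$. The facets of $P^n$ correspond to the elements of $\Delta_n$, and two facets are adjacent if and only if the scalar product is $1$. The ideal vertices correspond to those facets of the Gosset polytope that are cross-polytopes.
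\[
\begin{array}{l|cccc}
n&5&6&7&8\\\hline
\text{elements of }\Delta_n&16&27&56&240\\
\text{elements adjacent to a given one}&10&16&27&56\\
\text{elements orthogonal to a given one}&5&10&27&126\\
\text{ideal vertices of }P^n&10&27&126&2160
\end{array}
\]

The link of an ideal vertex is an $(n-1)$-cube. We call two facets \textit{parallel} if they give opposite sides of such a cube. The product of the reflections in two parallel facets is parabolic, and the pair determines the ideal vertex. Parallel facets correspond to orthogonal roots. By the table, the number of orthogonal pairs is $n-1$ times the number of ideal vertices. Hence all orthogonal pairs are parallel.

\begin{lem}\label{coloring}
For $5\leq n\leq8$ the facets of $P^n$ can be colored such that
\begin{enumerate}
\item adjacent facets have different colors,
\item any two facets of the same color are joined by a chain of facets of that color in which consecutive ones are parallel,
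\item any two different colors occur on a pair of adjacent or parallel facets.
\end{enumerate}
\end{lem}

\begin{proof}
For $n=5,6$ any two facets are adjacent or parallel, and we give each facet its own color.

For $n=7$ let $\omega\in\Delta_8$ be the root defining $\Delta_7$. The only element of $\Delta_7$ having negative scalar product with $\beta\in\Delta_7$ is $\omega-\beta$. Group the $28$ sets $\{\beta,\omega-\beta\}$ into pairs. Given such a pair $\{\beta,\omega-\beta\}$, $\{\gamma,\omega-\gamma\}$, we may assume $\beta\perp\gamma$, since $\langle\beta,\gamma\rangle+\langle\beta,\omega-\gamma\rangle=1$. Then also $\omega-\beta\perp\omega-\gamma$. We take $\{\beta,\gamma\}$ and $\{\omega-\beta,\omega-\gamma\}$ as color classes.

For $n=8$ the orthogonality graph on the $120$ root lines is regular of degree $63$. By Dirac's theorem it has a Hamiltonian cycle, and hence a perfect matching. We take the resulting sets $\{\pm\beta,\pm\gamma\}$ as color classes.
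\end{proof}

\begin{prop}\label{cores}
For $5\leq n\leq8$ there is a closed simply connected $n$-manifold $X_n$ containing an $n$-dimensional hyperbolic core. The manifold $X_5$ can be chosen to be a hypersurface of $S^6$.
\end{prop}

\begin{proof}
Let $G$ be the reflection group of $P^n$. The coloring of Lemma \ref{coloring}, with $c$ colors, defines a surjection $G\to(\bbZ/2)^c$. Let $\Gamma$ be its kernel. By (1), $\Gamma$ is torsion-free and meets the stabilizer of each ideal vertex in a group of translations. So $\bbH^n/\Gamma$ has a hyperbolic core $W$.

The parabolic elements of $\Gamma$ generate a normal subgroup $\Gamma_0$ of $G$. If $s,t$ are reflections in parallel facets, then $(st)^2\in\Gamma_0$, and $st\in\Gamma_0$ if the colors agree. By (2) and (3), the group $G/\Gamma_0$ is generated by $c$ commuting involutions. Thus $\Gamma_0=\Gamma$. Every boundary torus of $W$ bounds an oriented manifold, which can be made simply connected by surgery on circles. Gluing these manifolds to $W$ gives a closed manifold $X_n$. It is simply connected by van Kampen's theorem.

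Now let $n=5$. As for the analogous manifolds in \cite{DJ}, the core $W$ is stably parallelizable. To see this, let $b$ be the Gram matrix of the $16$ unit normals of $P^5$ in $\bbR^{5,1}$, and let $b_\tau$ be obtained by multiplying its off-diagonal entries by $\tau\in[0,1]$. Since $P^5$ is right-angled, the maps $v\mapsto v-2b_\tau(e_i,v)e_i$ define a representation of $G$ on $\bbR^{16}$ for every $\tau$. For $\tau=0$ it is trivial on $\Gamma$. For $\tau=1$ it surjects onto $\bbR^{5,1}$, and $G$ acts trivially on the kernel. So the flat bundle associated with $\bbR^{5,1}$, which is $TW\oplus\bbR$, is stably trivial.

In particular $W$ is spin. Every spin structure on $T^4$ bounds, because the signature vanishes. Hence $X_5$ can be chosen spin. By \cite{Sm}, a closed simply connected spin $5$-manifold is determined by its second homology group, which has the form $\bbZ^j\oplus F\oplus F$ with $F$ finite. Embed a wedge of $j$ two-spheres and a Moore space of type $(F,2)$ in $\bbR^6$. The boundary of a smooth regular neighborhood is simply connected and spin, and has this homology group by Alexander duality. So it is diffeomorphic to $X_5$.
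\end{proof}

\section{Existence of metrics}

\subsection{The case of large codimension}

Fix $d$ and $n\geq2d+3$. In this subsection all stages are $\cP_\eps$-stages. We call a compact $n$-manifold $Q$ \textit{thin} if it is built from handles of index at most $d$. Then $(Q,\partial Q)$ is $(d+2)$-connected. By general position, maps of complexes of dimension at most $d$ into $Q$ or $\partial Q$ can be deformed to embeddings, and homotopies between embeddings can be deformed to isotopies.

We are not able to attach ordinary handles of high index. The next lemma serves as a substitute.

\begin{lem}\label{engulf}
Let $V$ be a thin stage, and let $Q$ be obtained from $V$ by attaching handles of index at most $k\leq d$. Then there is a thin stage $V'\subset\Int Q$ extending $V$ such that
\begin{enumerate}
\item[(a)] $Q$ is obtained from $V'$ by attaching handles of index at most $k$,
\item[(b)] the identity of $Q$ is homotopic, relative to $V$, to a map into $V'$.
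\end{enumerate}
\end{lem}

\begin{proof}
For $k\leq2$ all handles are available, and we take for $V'$ the complement of a collar in $Q$. Let $k\geq3$ and assume the lemma for $k-1$.

Order the handles by index, and let $Q_0$ be the union of $V$ and those of index less than $k$. The induction hypothesis gives a stage $V_1\subset Q_0$ and a deformation of $Q_0$ into $V_1$ relative to $V$. This deformation moves the attaching spheres of the $k$-handles into $V_1$. We move them further, within $V_1$, to disjoint embedded spheres in $\partial V_1$ that miss the handles of $Q_0$ over $V_1$. The final spheres can be regarded as lying in $\partial Q_0$. As $Q_0$ is thin, the whole homotopy can be deformed, with fixed ends, to an isotopy in $\partial Q_0$. We slide the $k$-handles along this isotopy. They are then attached directly to $V_1$. Let $Q_1$ be the union of $V_1$ and these handles. Then:
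\begin{itemize}
\item $Q$ is obtained from $Q_1$ by attaching handles of index less than $k$.
\item $Q$ deforms into $Q_1$ relative to $V$. Indeed, as maps of pairs into $(Q,V_1)$, the new core disks are homotopic to the old ones followed by the tracks of their boundaries under the deformation of $Q_0$.
\end{itemize}

Let $H$ be one of the $k$-handles. Choose a closed stably parallelizable hyperbolic manifold $X^k$ to which Proposition \ref{handle}(2) applies. Since $n\geq2k+1$, it embeds in $S^n$ with trivial normal bundle. The complement $B$ of a tubular neighborhood is simply connected. By Alexander duality it is $(n-k-2)$-connected, and $H_{n-k-1}(B)$ is generated by a normal sphere. So Lemma \ref{compare} applies with $q=n-k-1\leq n-4$. It decomposes $H$ into the $X$-handle $C\times D^{n-k}$ and handles of index at most $k$.

Let $H'\subset H$ be the union of the $X$-handle and those further handles whose index is less than $k$. The contractible space $H$ arises from $H'$ by attaching $k$-cells, so $H'$ is $(k-2)$-connected. The attaching sphere of $H$ bounds the oriented manifold $C$ in $H'$. By the Hurewicz theorem it is null-homotopic in $H'$. Since $H$ is contractible, its core disk is therefore homotopic into $H'$ relative to the boundary.

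We do this for the $k$-handles one after the other, choosing $X$ anew each time. The union $V_2$ of $V_1$ and the $X$-handles is a thin stage extending $V_1$. Let $Q_2$ be the union of $V_1$ and the sets $H'$. Then $Q_1$ deforms into $Q_2$ relative to $V_1$, and $Q_1$ is obtained from $Q_2$ by attaching $k$-handles. Moreover, $Q_2$ is obtained from $V_2$ by attaching handles of index less than $k$. Applying the induction hypothesis to $V_2\subset Q_2$ gives $V'$. Both (a) and (b) follow by going through the chain $V'\subset Q_2\subset Q_1\subset Q$.
\end{proof}

We say that an open manifold has \textit{handle dimension at most $d$} if it is the union of compact submanifolds $\emptyset=Q_1\subset Q_2\subset\dots$, each obtained from the previous one by attaching a collar and handles of index at most $d$. This holds if there is a proper Morse function which is bounded below and has no critical points of index greater than $d$.

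\begin{thm}\label{stable}
Let $Z$ be an open $n$-manifold of handle dimension at most $d$, where $n\geq2d+3$. For every $\eps>0$ there is a complete metric on $Z$ with
\[
\sec\geq-1\qquad\text{and}\qquad\Ric_2\leq-1+\eps.
\]
In particular, this holds for the total space of every vector bundle of rank at least $d+3$ over a $d$-dimensional manifold without boundary.
\end{thm}

\begin{proof}
After decreasing $\eps$ and rescaling, it is enough to find a complete metric satisfying $\cP_\eps$. We construct thin stages $V_j$, each extending the previous one, such that $Q_j$ is obtained from $V_j$ by attaching handles of index at most $d$, and $Q_j\subset V_{j+1}$.

Start with $V_1=\emptyset$. Given $V_j$, apply Lemma \ref{engulf} to $V_j\subset Q_{j+1}$ to obtain $V'$. By (b), the cores of the handles of $Q_j$ over $V_j$ are homotopic into $\Int V'$ relative to $V_j$. They have dimension at most $d$, and $V_j$ is thin. So by general position they are carried into $\Int V'$ by an ambient isotopy of $Q_{j+1}$ which is fixed on $V_j$ and near the boundary. By an isotopy of the same kind, $Q_j$ can be shrunk into any neighborhood of the union of $V_j$ and these cores. Hence there is a diffeomorphism $\psi$ of $Q_{j+1}$ fixing $V_j$ with $\psi(Q_j)\subset V'$. We put $V_{j+1}\coloneqq\psi^{-1}(V')$, with the pulled back metric.

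The stages $V_j$ exhaust $Z$ and define the required metric. For a vector bundle, use the Morse function $f+|v|^2$, where $f$ is a proper nonnegative Morse function on the base.
\end{proof}

\subsection{The case of small dimension}

Here all stages are $\cN$-stages. Closed manifolds of dimension $k$ provide handles of index $k$, and these handles in turn provide closed manifolds of dimension $k+1$. We use that a compact $n$-manifold without closed components is built from handles of index at most $n-1$.

\begin{prop}\label{five}
All indices $k\leq5$ are available for $\cN$.
\end{prop}

\begin{proof}
Let $3\leq k\leq5$ and suppose that all smaller indices are available. Then the complement of the hyperbolic core in $X_k$ is a stage. So $X_k$ is roomy by Corollary \ref{closing}, and $X_k$-handles can be attached by Proposition \ref{handle}(3). For $k=3,4$ these are ordinary handles.

The hypersurface $X_5\subset S^6$ is simply connected. By van Kampen's theorem, so are both of its complementary components. Lemma \ref{compare} with $n=6$ and $q=1$ decomposes $D^5\times D^1$ into an $X_5$-handle and handles of index at most $4$. Taking the product with $D^{n-6}$ gives such a decomposition of $D^5\times D^{n-5}$ for every $n\geq6$.
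\end{proof}

\begin{thm}\label{open}
Every connected open manifold of dimension $3\leq n\leq6$ has a complete metric with $\Ric_2<0$. The same holds for open manifolds of dimension $n>6$ and handle dimension at most $5$.
\end{thm}

\begin{proof}
A connected open $n$-manifold has handle dimension at most $n-1$. So in both cases Proposition \ref{five} turns the $Q_j$ into stages, each extending the previous one.
\end{proof}

\begin{thm}\label{closed}
Let $M$ be a closed connected manifold of dimension $3\leq n\leq8$. There is a closed simply connected manifold $N$ such that $M\#N$ has a metric with $\Ric_2<0$. For $n\leq6$ one can take $N=X_n$, independently of $M$.
\end{thm}

\begin{proof}
The manifold $M\#X_n$ contains a hyperbolic core $W$. Its complement $V$ is built from handles of index at most $n-1$. For $n\leq6$ the claim follows from Proposition \ref{five} and Corollary \ref{closing}.

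Let $n\in\{7,8\}$. We build $V$ handle by handle, and only the indices $k\in\{6,7\}$ need attention. For such a handle choose a closed hyperbolic spin manifold $X^k$ as in Proposition \ref{handle}(2). The spin bordism groups vanish in dimensions $6$ and $7$. So $X=\partial A$ for a compact spin manifold $A$, which we make $2$-connected by surgery. The closed manifold
\[
Y\coloneqq\partial(A\times D^{n-k})=(X\times D^{n-k})\cup(A\times S^{n-k-1})
\]
is simply connected by van Kampen's theorem, and the pair
\[
(A\times S^{n-k-1},D^k\times S^{n-k-1})
\]
is $2$-connected. By Lemma \ref{compare}, the $X$-handle and further handles of index at most $n-3\leq5$ produce the desired handle together with a connected summand $Y$ in the interior. The boundary, and hence the remaining attaching maps, are not affected by this summand.

In the end we obtain a stage which differs from $V$ by finitely many simply connected summands. Corollary \ref{closing} applies to its union with $W$.
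\end{proof}

\section{Discussion of the topological consequences}

If $n\geq3$, $\sec\geq-1$ and $\Ric_2\leq-1$, then $\sec\leq0$. A complete manifold with these bounds is therefore aspherical. By Theorem \ref{stable}, no restriction on the homotopy type remains once the second bound is relaxed.

\begin{cor}
Let $K$ be a countable CW complex of dimension $d$, let $n\geq2d+3$ and $\eps>0$. Then $K$ is homotopy equivalent to a complete $n$-manifold with $\sec\geq-1$ and $\Ric_2\leq-1+\eps$.
\end{cor}

\begin{proof}
Enumerate the cells so that each is attached to earlier ones. By general position they can be realized one at a time by handles embedded in $\bbR^n$. The union of the resulting handlebodies is an open manifold of handle dimension at most $d$ which is homotopy equivalent to $K$. Now apply Theorem \ref{stable}.
\end{proof}

In the theorem of Anderson \cite{An1} the base of the vector bundle is negatively curved and the rank is arbitrary. In Theorem \ref{stable} the base is arbitrary and the rank is large. The only positive curvature in that construction comes from the $2$-handles.

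On closed manifolds, negative sectional curvature excludes finite fundamental groups, torsion, and subgroups $\bbZ^2$. Since every finitely presented group is the fundamental group of a closed manifold in each dimension $n\geq4$, Theorem \ref{closed} gives the following.

\begin{cor}
For $4\leq n\leq8$, every finitely presented group is the fundamental group of a closed $n$-manifold with $\Ric_2<0$.
\end{cor}

\begin{ex}
A Dehn filling of a hyperbolic core $W^n$ is obtained by gluing a copy of $T^{n-2}\times D^2$ to each boundary torus. If the filling curves are long, then it has a metric with $\sec\leq0$ \cite{Sc} and an Einstein metric of negative scalar curvature \cite{An2}. The manifold $T^{n-2}\times D^2$ is built from handles of index at most $n-2$. So for $n\leq7$, Proposition \ref{five} and Corollary \ref{closing} give a metric with $\Ric_2<0$ on every Dehn filling, however short the filling curves are.
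\end{ex}

The bounds on the dimension in Theorems \ref{open} and \ref{closed} come from the supply of hyperbolic manifolds, whereas Sections 2 to 4 apply in all dimensions. If $S^k$ contained a $k$-dimensional hyperbolic core for all $3\leq k\leq n$, then the proofs above would give $\Ric_2<0$ on every closed $n$-manifold. We do not know whether such cores exist for $k\geq5$. Thus it remains open whether the summand $N$ in Theorem \ref{closed} can be omitted for $n\geq5$, and whether that theorem holds for $n\geq9$.

\begin{thebibliography}{IMM24}

\bibitem[And87]{An1}
M.~T. Anderson, \emph{Metrics of negative curvature on vector bundles}, Proc. Amer. Math. Soc. \textbf{99} (1987), 357--363.

\bibitem[And06]{An2}
M.~T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. \textbf{73} (2006), 219--261.

\bibitem[Bro89]{Br}
R.~Brooks, \emph{A construction of metrics of negative Ricci curvature}, J. Differential Geom. \textbf{29} (1989), 85--94.

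\bibitem[DJ91]{DJ}
M.~W. Davis and T.~Januszkiewicz, \emph{Convex polytopes, Coxeter orbifolds and torus actions}, Duke Math. J. \textbf{62} (1991), 417--451.

\bibitem[GL91]{GL}
C.~R. Graham and J.~M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. \textbf{87} (1991), 186--225.

\bibitem[GY86]{GY}
L.~Z. Gao and S.-T. Yau, \emph{The existence of negatively Ricci curved metrics on three manifolds}, Invent. Math. \textbf{85} (1986), 637--652.

\bibitem[IMM24]{IMM}
G.~Italiano, B.~Martelli and M.~Migliorini, \emph{Hyperbolic manifolds that fibre algebraically up to dimension 8}, J. Inst. Math. Jussieu \textbf{23} (2024), 609--646.

\bibitem[Iva04]{Iv1}
D.~Ivan\v si\'c, \emph{Hyperbolic structure on a complement of tori in the 4-sphere}, Adv. Geom. \textbf{4} (2004), 119--139.

\bibitem[Iva12]{Iv2}
D.~Ivan\v si\'c, \emph{A topological 4-sphere that is standard}, Adv. Geom. \textbf{12} (2012), 461--482.

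\bibitem[KT76]{KT}
D.~M. Kan and W.~P. Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology \textbf{15} (1976), 253--258.

\bibitem[Loh94]{Lo}
J.~Lohkamp, \emph{Metrics of negative Ricci curvature}, Ann. of Math. (2) \textbf{140} (1994), 655--683.

\bibitem[PV05]{PV}
L.~Potyagailo and E.~Vinberg, \emph{On right-angled reflection groups in hyperbolic spaces}, Comment. Math. Helv. \textbf{80} (2005), 63--73.

\bibitem[Sar15]{Sa}
H.~Saratchandran, \emph{A four dimensional hyperbolic link complement in a standard $S^4$}, arXiv:1503.07778.

\bibitem[Sch89]{Sc}
V.~Schroeder, \emph{A cusp closing theorem}, Proc. Amer. Math. Soc. \textbf{106} (1989), 797--802.

\bibitem[Sma62]{Sm}
S.~Smale, \emph{On the structure of 5-manifolds}, Ann. of Math. (2) \textbf{75} (1962), 38--46.

\bibitem[Sul79]{Su}
D.~Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, Geometric topology (Athens, Ga., 1977), Academic Press, 1979, 543--555.

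\bibitem[Wal71]{Wa}
C.~T.~C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) \textbf{3} (1971), 597--604.

\bibitem[WZ26]{WZ}
W.~Wang and J.~Zhu, \emph{The metric extension problem under positive and negative curvature conditions}, arXiv:2609.21518.

\end{thebibliography}

\end{document}
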